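\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{\bf Unique continuation after blow-up for the corotational harmonic map heat flow in dimensions three to six}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the corotational harmonic map heat flow
$$
v_t=v_{rr}+\frac{d-1}{r}v_r-\frac{d-1}{2r^2}\sin 2v, \quad r>0,
$$
in the dimensions $3\leq d\leq 6$, where both finite time blow-up and non-uniqueness of weak solutions are known to occur. We identify a critical angle $\Lambda$ such that a singular datum generates, locally in time, exactly one solution if its limit at the origin lies at a distance larger than $\Lambda$ from the equator, and at least two if this distance is smaller than $\Lambda$. Neither regularity at the origin nor an energy inequality is assumed. We then show that a blow-up modelled on a shrinker which crosses the equator once always falls into the first case. This proves the uniqueness of the continuation conjectured by Biernat and Bizo\'n in 2011. As a consequence, every smooth non-decreasing datum going from $0$ to $n\pi$ generates a unique global solution, which has exactly $n$ singular times and converges to a constant map.
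\end{abstract}

\section{Introduction}

This paper deals with the continuation past a singularity for the harmonic map heat flow $u_t=\Delta u+|\nabla u|^2u$ from $\mathbb{R}^d$ into the unit sphere $\mathbb{S}^d$. We work with corotational maps,
$$
u(x,t)=\Big(\frac{x}{r}\sin v(r,t),\ \cos v(r,t)\Big), \quad r=|x|,
$$
for which the flow becomes
\begin{equation}\label{eq1}
v_t=\Delta v-\frac{d-1}{2r^2}\sin 2v, \qquad \Delta v=v_{rr}+\frac{d-1}{r}v_r,
\end{equation}
and we assume throughout that
\begin{equation}\label{range}
3\leq d\leq 6.
\end{equation}
The multiples of $\pi$ represent the two poles of the sphere, while $v\equiv\pi/2$ is a singular stationary solution, the \emph{equator map}. Eq. \eqref{eq1} is invariant under $v\mapsto-v$, $v\mapsto v+\pi$ and $v\mapsto v(\lambda r,\lambda^2t)$. Given a time interval $I$, we say that

$\bullet$ $v$ is an \emph{admissible solution} if it is continuous on $(0,\infty)\times I$, solves Eq. \eqref{eq1} classically for $t>\inf I$ and, uniformly for $t$ in compact subsets of $I$, it is bounded for $r\geq1$ and satisfies $r^{d-2}v(r,t)\to0$ as $r\to0$.

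$\bullet$ $v$ is a \emph{regular solution} with \emph{pole value} $j\pi$, $j\in\mathbb{Z}$, if it is admissible and $(v-j\pi)/r$ is bounded, uniformly for $t$ in compact subsets of $I$.

Regular solutions define smooth maps for $t>\inf I$. The admissible class is much larger, and it contains the angle of every corotational weak solution with $\nabla u\in L^\infty_tL^2_x$ and $u_t\in L^2_{t,x}$. Indeed, such a map is continuous away from the origin, its angle solves Eq. \eqref{eq1} in the sense of distributions and is therefore smooth, and the Cauchy-Schwarz inequality gives $|v(r,t)-v(1,t)|\leq C(1+r^{1-d/2})$.

In dimension $d\geq3$ smooth solutions of the flow may blow up in finite time \cite{CG89}. Global weak solutions exist \cite{CS89}, but in general they are not unique \cite{Co90}. It is thus natural to ask whether the flow is still determined by its initial datum after a singularity has formed.

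In the range \eqref{range}, Fan \cite{Fan99} constructed for every $n\geq1$ a backward self-similar solution, or \emph{shrinker}, crossing the equator $n$ times. There are no such solutions for $d\geq7$ \cite{BW15}. The existence of a monotone shrinker which is stable under corotational perturbations was proved for $d=3$ in \cite{BD18,BDS17} and recently for $d=4,5,6$ in \cite{AKS26}. These stability results describe the solution up to the blow-up time.

At the blow-up time a shrinker leaves a constant angle as its trace, and the candidates for its continuation are the forward self-similar solutions, or \emph{expanders}. Germain and Rupflin \cite{GR11} showed that, in the range \eqref{range}, different expanders may start from the same angle. Germain, Ghoul and Miura \cite{GGM17} proved that singular data close to the equator generate two different stable solutions, both satisfying the local energy inequality, and discussed additional conditions which restore uniqueness. Expanders without symmetry are studied in \cite{DL21,De19,Li26}.

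In spite of this non-uniqueness, Biernat and Bizo\'n \cite{BB11} found numerically that exactly one expander can be glued to the shrinker with one crossing, and that it takes the origin to the opposite pole. They conjectured that the generic blow-up is continued uniquely in this way \cite[Conjecture 1]{BB11}. They also described a global picture, in which the map unwinds through finitely many such singularities and finally becomes constant. To the best of our knowledge, the uniqueness has not been proved so far, even among self-similar continuations.

Our approach comes from the theory of \emph{peaking solutions} to reaction-diffusion equations, that is, solutions which are regular both before and after the blow-up time. Iagar, S\'anchez and Sarri\'on-Pedralva \cite{ISS26}, extending the work of Galaktionov and V\'azquez \cite{GV97}, study the self-similar profiles of a quasilinear Hardy-H\'enon equation as trajectories of a three-dimensional autonomous system and sort them by their crossings with the singular stationary solution. They obtain the continuation from the position of the tail of the profile, by showing that the minimal solution starting from the blow-up trace is self-similar. We use this scheme to prove uniqueness of the continuation instead of its existence.

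\section{Main results}

Shrinkers and expanders are solutions of the form $f(r/\sqrt{T-t})$ and $g(r/\sqrt{t-T})$, with bounded and non-constant profiles, and we give the same names to the profiles. They solve, respectively,
\begin{align}
f''+\Big(\frac{d-1}{\xi}-\frac{\xi}{2}\Big)f'&=\frac{d-1}{2\xi^2}\sin 2f, \label{ODE.b}\\
g''+\Big(\frac{d-1}{\xi}+\frac{\xi}{2}\Big)g'&=\frac{d-1}{2\xi^2}\sin 2g. \label{ODE.f}
\end{align}
We denote by $f_a$ and $g_a$ the solutions to \eqref{ODE.b} and \eqref{ODE.f} which vanish at $\xi=0$ with slope $a$. A bounded $f_a$ with $a>0$ that takes the value $\pi/2$ exactly once is called a \emph{fundamental shrinker}. Fan's first shrinker and the stable shrinkers of \cite{BD18,AKS26} are of this type. Every $g_a$ has a limit at infinity, and we introduce the \emph{critical angle}
\begin{equation}\label{Lambda}
\Lambda:=\sup_{a>0}g_a(\infty)-\frac{\pi}{2}.
\end{equation}
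We shall see that $0<\Lambda<\pi/2$. Our first result shows that this number separates uniqueness from non-uniqueness.

\begin{theorem}\label{th.threshold}
Let $d$ be as in \eqref{range} and let $v_0$ be bounded and continuous on $(0,\infty)$.
\begin{enumerate}
\item[(a)] Assume that
\begin{equation}\label{cond.u}
\limsup_{r\to0}|v_0(r)-\pi|<\frac{\pi}{2}-\Lambda.
\end{equation}
Then there are $T^*\in(0,\infty]$ and an admissible solution $v$ on $[0,T^*)$ with datum $v_0$, whose maximal interval of regularity is $(0,T^*)$ and whose pole value is $\pi$. Any admissible solution with datum $v_0$ coincides with $v$ as long as both are defined.
\item[(b)] Assume that $v_0(r)\to\ell\in(\pi/2+\Lambda,\pi)$ as $r\to0$. Then there is exactly one expander $g$ with $g(\infty)=\ell$. It decreases from $\pi$ to $\ell$, and $v(\xi\sqrt{t},t)\to g(\xi)$ as $t\to0$, locally uniformly on $[0,\infty)$.
\item[(c)] Assume that $\limsup_{r\to0}|v_0(r)-\pi/2|<\Lambda$. Then there are two admissible solutions with datum $v_0$ which are regular for small $t>0$, with pole values $0$ and $\pi$.
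\end{enumerate}
\end{theorem}

By the invariances of Eq. \eqref{eq1}, the same holds around every pole and every equatorial level. The phenomenon in part (c) is the one discovered in \cite{GR11,GGM17}, and we include it to show that \eqref{cond.u} is sharp. The main point is part (a), where the competing solutions are not required to be self-similar, bounded, regular or confined to a hemisphere. The next theorem answers the question of \cite{BB11}.

\begin{theorem}\label{th.cont}
Let $d$ be as in \eqref{range} and let $f$ be a fundamental shrinker. Then $b:=f(\infty)$ belongs to $(\pi/2+\Lambda,\pi)$, so that exactly one expander $g$ satisfies $g(\infty)=b$. Let moreover $v$ be a regular solution on $[0,T)$ with pole value $0$ such that
\begin{equation}\label{before}
\lim_{t\nearrow T}v(\xi\sqrt{T-t},t)=f(\xi), \quad \xi>0.
\end{equation}
Then there is $T'>T$ such that $v$ has exactly one admissible extension to $[0,T']$. This extension is regular on $(T,T']$ with pole value $\pi$, and
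\begin{equation}\label{after}
\lim_{r\to0}v(r,T)=b, \qquad \lim_{t\searrow T}v(\xi\sqrt{t-T},t)=g(\xi), \quad \xi\geq0.
\end{equation}
\end{theorem}

The behavior \eqref{before} is the one obtained in \cite{BDS17,AKS26} for small perturbations of the stable shrinker. We do not use these results. Instead, we derive \eqref{before} for an explicit class of large data, namely those which never cross an equatorial level downwards:
\begin{equation}\label{H}
\text{there are no } j\in\mathbb{Z} \text{ and } r_1<r_2 \text{ such that } v_0(r_1)>\Big(j+\frac12\Big)\pi>v_0(r_2).
\end{equation}
All non-decreasing data satisfy \eqref{H}.

\begin{theorem}\label{th.global}
Let $d$ be as in \eqref{range}. Let $v_0$ be a continuous function satisfying \eqref{H} such that $v_0$ and $v_0/r$ are bounded. Then there is exactly one admissible solution $v$ on $[0,\infty)$ with datum $v_0$, and the following properties hold.

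$\bullet$ The solution is regular except at finitely many times $T_1<\dots<T_k$, $k\geq0$. At each of them the pole value increases by $\pi$.

$\bullet$ At $T=T_i$, the function $v-(i-1)\pi$ satisfies \eqref{before} and \eqref{after} for some fundamental shrinker.

$\bullet$ If $v_0(r)\to n\pi$ as $r\to\infty$ for some integer $n$, then $k=n$ and $v(\cdot,t)\to n\pi$ locally uniformly as $t\to\infty$.
\end{theorem}

\noindent\textbf{Remark.} Theorem \ref{th.cont} proves the part of \cite[Conjecture 1]{BB11} which concerns the continuation, and Theorem \ref{th.global} proves the global picture on $\mathbb{R}^d$ for the data \eqref{H}. We do not prove that \eqref{before} is generic among all data, and we do not consider continuations without symmetry or the domain $\mathbb{S}^d$. For a shrinker with $n\geq2$ crossings, Theorem \ref{th.threshold} gives uniqueness if $|f(\infty)-\pi/2|>\Lambda$ and non-uniqueness if $|f(\infty)-\pi/2|<\Lambda$. We do not establish the number of self-similar continuations found numerically in \cite{BB11}, which is $2n-3$ for $d=3,4$ and $2n-1$ for $d=5,6$.

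\medskip

The proofs rest on two observations. The first one is that shrinkers and expanders lie in the two halves of a single phase space, and the smooth harmonic map, which lies in the plane between them, separates their tails. No numerical information on the profiles is then needed. The second one is that the minimal and maximal solutions starting from a constant angle, which are self-similar by the argument of \cite[Proposition 3.1]{ISS26} and \cite{GV97}, enclose all the admissible solutions. The outermost mean curvature flows starting from a cone play a similar role in \cite{CDS24}. We also use a scalar substitute for the maximum principle of J\"ager and Kaul \cite{JK79} for maps into a hemisphere. In Theorem \ref{th.global}, the instability of the singular stationary solution and the intersection number are employed in the spirit of \cite{MM04}.

\medskip

\noindent\textbf{Structure of the paper.} Section \ref{sec.phase} contains the phase space analysis. The barriers needed for Eq. \eqref{eq1} are collected in Section \ref{sec.prep}. Theorems \ref{th.threshold} and \ref{th.cont} are proved in Section \ref{sec.unique}, and Theorem \ref{th.global} in Section \ref{sec.global}.

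\section{The autonomous system. Analysis of the profiles}\label{sec.phase}

Let $F$ be a solution to \eqref{ODE.b} or \eqref{ODE.f}. We set
$$
\eta=\ln\xi, \qquad X=\mp\frac{\xi^2}{2}, \qquad Y=F(\xi), \qquad Z=\xi F'(\xi),
$$
with the minus sign for \eqref{ODE.b}. Both equations become
\begin{equation}\label{syst}
\dot X=2X, \qquad \dot Y=Z, \qquad \dot Z=-(d-2+X)Z+\frac{d-1}{2}\sin 2Y.
\end{equation}
The trajectories in the invariant plane $\{X=0\}$, with $\eta=\ln r$, are the stationary solutions to Eq. \eqref{eq1}, analyzed in \cite{JK83}. Along any trajectory,
\begin{equation}\label{energy}
E:=\frac{Z^2}{2}-\frac{d-1}{2}\sin^2Y \quad \text{satisfies} \quad \dot E=-(d-2+X)Z^2.
\end{equation}
We record the following consequence of \eqref{energy}.

\smallskip

\noindent (E) If $E(\eta_0)>0$ and $d-2+X\geq0$ for $\eta\leq\eta_0$, then $|Z|\geq\sqrt{2E(\eta_0)}$ for $\eta\leq\eta_0$. Hence $Y$ is monotone and unbounded on $(-\infty,\eta_0]$.

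\subsection{Critical points and bounded profiles}

Up to translations by multiples of $\pi$ in $Y$, the critical points are $P_0=(0,0,0)$ and $P_1=(0,\pi/2,0)$. The eigenvalues at $P_0$ are $2$, $1$ and $1-d$. The trajectories on its two-dimensional unstable manifold are the $f_a$ when $X<0$ and the $g_a$ when $X>0$, with $a\in\mathbb{R}$. They depend continuously on $a$. In the plane $\{X=0\}$ this manifold contains the harmonic map $\Theta$ with $\Theta(r)\sim r$ as $r\to0$, and $g_a(\xi/a)\to\Theta(\xi)$ locally uniformly as $a\to\infty$.

The eigenvalues at $P_1$ are $2$ and the roots of $\lambda^2+(d-2)\lambda+d-1$. Under \eqref{range} these roots are not real, since
\begin{equation}\label{hardy}
\frac{(d-2)^2}{4}<d-1.
\end{equation}
Along $\Theta$ the function $E$ decreases from $0$, so $\Theta$ stays in $(0,\pi)$ and spirals into $P_1$. In particular, $\Theta$ increases up to a first maximum $\Theta_*\in(\pi/2,\pi)$, reached at a finite value of $\eta$.

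With $\rho_\pm(\xi)=\xi^{d-1}e^{\pm\xi^2/4}$, equations \eqref{ODE.b} and \eqref{ODE.f} read
\begin{equation}\label{div}
(\rho_\mp F')'=\frac{d-1}{2\xi^2}\rho_\mp\sin 2F,
\end{equation}
and l'H\^opital's rule gives
\begin{equation}\label{weights}
\frac{1}{\rho_-(\xi)}\int_\xi^\infty\frac{\rho_-(s)}{s^2}\,ds+\frac{1}{\rho_+(\xi)}\int_0^\xi\frac{\rho_+(s)}{s^2}\,ds\leq\frac{C}{\xi^3}, \quad \xi\geq1.
\end{equation}

\begin{lemma}\label{lem.bounded}
\begin{enumerate}
\item A bounded solution $F$ to \eqref{ODE.b} or \eqref{ODE.f} on $(0,\infty)$ is either a constant in $\frac{\pi}{2}\mathbb{Z}$, or has the form $j\pi\pm f_a$, respectively $j\pi\pm g_a$, with $a>0$. It has a limit at infinity, and for some $C=C(d)$,
\begin{equation}\label{tail}
|F(\xi)-F(\infty)|+\xi|F'(\xi)|\leq C\xi^{-2}, \quad \xi\geq1.
\end{equation}
\item For $a>0$, every $g_a$ and every bounded $f_a$ takes values in $(0,\pi)$ for $\xi>0$.
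\item Two bounded solutions to \eqref{ODE.b} with the same limit at infinity coincide.
\item A bounded $f_a$ with $a>0$ crosses $\pi/2$. A fundamental shrinker satisfies $f'>0$ and $f(\infty)<\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. For $\xi\leq1$ we have $d-2+X\geq1/2$, so (E) gives $E\leq0$. The trajectory is thus bounded as $\eta\to-\infty$ and, by \eqref{energy} and LaSalle's principle, it tends to a critical point. If this point is a translate of $P_1$, where $E$ is minimal, then $E$ is constant for $\xi\leq1$ and $F$ is constant. Otherwise the trajectory lies on the unstable manifold of a translate of $P_0$.

For \eqref{ODE.f} we integrate \eqref{div} from the origin. For \eqref{ODE.b}, $\rho_-F'$ has a limit at infinity, which is zero because $F$ is bounded, and we integrate from infinity. In both cases \eqref{weights} gives \eqref{tail}.

2. Along $g_a$, $E$ decreases from $0$. Along a bounded $f_a$, it decreases from $0$ until $\xi^2=2(d-2)$ and then increases to $-\frac{d-1}{2}\sin^2f_a(\infty)\leq0$. Hence $E<0$, and $\sin Y$ never vanishes.

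3. Integrating \eqref{div} twice from infinity, we find that the difference $D$ of the two solutions satisfies $\sup_{[\xi,\infty)}|D|\leq C\xi^{-2}\sup_{[\xi,\infty)}|D|$. Thus $D$ vanishes for large $\xi$, and therefore everywhere.

4. The function $\rho_-f_a'$ vanishes at $0$ and at infinity. By \eqref{div}, it increases where $f_a<\pi/2$ and decreases where $f_a>\pi/2$. So $f_a$ has to cross $\pi/2$, and $\rho_-f_a'>0$ if it does so only once. The limit is not $\pi$ by part 3.
\end{proof}

\subsection{Separation of the tails}

The following result is the reason why the continuation is unique.

\begin{proposition}\label{prop.sep}
Every fundamental shrinker $f$ satisfies
$$
\frac{\pi}{2}<\frac{\pi}{2}+\Lambda\leq\Theta_*<f(\infty)<\pi.
$$
\end{proposition}

\begin{proof}
We divide the proof into three steps.

\step{Step 1. An identity on the first arc.} Let $F$ be either $f$ or some $g_a$ with $a>0$, and let $(0,M)$ be the range of $F$ on the maximal interval starting at the origin on which $F'>0$. On this arc we write $Z=P(Y)$ and regard $X$ as a function of $Y$. Similarly, we write $Z=P_\Theta(Y)$ for $Y\in(0,\Theta_*)$ along $\Theta$. For $0<Y<\min\{M,\Theta_*\}$, the system \eqref{syst} gives
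$$
\frac{d}{dY}(P^2-P_\Theta^2)=-q\,(P^2-P_\Theta^2)-2XP, \qquad q:=\frac{2(d-2)}{P+P_\Theta}.
$$
Let $\mu>0$ solve $\mu'=q\mu$. It is increasing, hence bounded near $Y=0$. It is also bounded near the right endpoint, because $q\leq2(d-2)/P_\Theta$ and $\Theta_*$ is reached at a finite $\eta$. Since $P$ and $P_\Theta$ vanish at $Y=0$, we obtain
\begin{equation}\label{arc}
\mu(Y)\big(P^2-P_\Theta^2\big)(Y)=-2\int_0^Y\mu XP\,dY'.
\end{equation}

\step{Step 2. Comparison with $\Theta_*$.} For $F=f$ we have $X<0$ and $M=f(\infty)$, and $P\to0$ as $Y\to M$ by \eqref{tail}. If $M\leq\Theta_*$, the left hand side of \eqref{arc} has a non-positive upper limit as $Y\to M$, while the right hand side is positive and increasing. Hence $f(\infty)>\Theta_*$.

For $F=g_a$ we have $X>0$. If $M>\Theta_*$, we let $Y\to\Theta_*$ in \eqref{arc} and find a positive left hand side and a negative right hand side. Hence $M\leq\Theta_*$. If the arc ends at a finite $\xi$, then $M\in(\pi/2,\pi)$, and afterwards $E<-\frac{d-1}{2}\sin^2M$, so that $g_a$ never returns to the value $M$. In all cases $g_a\leq\Theta_*$, whence $\pi/2+\Lambda\leq\Theta_*$.

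\step{Step 3. Positivity of $\Lambda$.} Let $\mathcal{A}$ be the set of $a>0$ for which $g_a$ takes the value $\pi/2$. It is open, since crossings are transversal, and it contains all large $a$, since $\Theta$ crosses $\pi/2$. Thus $a_0=\inf\mathcal{A}$ is not in $\mathcal{A}$ and $g_{a_0}<\pi/2$ on $[0,\infty)$. Taking $a\in\mathcal{A}$ close to $a_0$, we can make the first zero $\xi_0$ of $h=g_a-\pi/2$ as large as we wish.

Assume that $g_a(\infty)\leq\pi/2$. Then $h>0$ on an interval $(\xi_0,\xi_1)$, with $\xi_1\leq\infty$ and $h(\xi_1)=0$. Let $\xi_*$ be a maximum point of $h$ in this interval. By \eqref{div} and \eqref{weights}, $|h'(\xi)|\leq Ch(\xi_*)\xi^{-3}$ on $(\xi_*,\xi_1)$. It follows that $h(\xi_*)\leq C\xi_0^{-2}h(\xi_*)$, which is false for large $\xi_0$. Therefore $\Lambda>0$.
\end{proof}

\subsection{Two unbounded profiles}

We shall use two unbounded solutions as barriers. From now on $\beta:=\pi-1/3$.

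\begin{lemma}\label{lem.sing}
\begin{enumerate}
\item There is a positive stationary solution $\psi$ to Eq. \eqref{eq1} with $\psi(\infty)=0$ and $\psi(r)\geq cr^{2-d}$ for small $r$, where $c>0$.
\item The solution $\chi$ to \eqref{ODE.b} with $\chi(1)=\beta$ and $\chi'(1)=0$ is increasing on $(0,1]$ and tends to $-\infty$ as $\xi\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $\psi$ be the trajectory in $\{X=0\}$ which enters $P_0$ from the side $Y>0$. Along it $E>0$ and $Z<0$, and $\dot E\leq-2(d-2)E$. Hence $|Z|\geq\sqrt{2E}\geq\sqrt{2E(0)}\,e^{-(d-2)\eta}$ for $\eta\leq0$, and we integrate.

2. We follow the trajectory backwards from $\eta=0$, where $\chi$ has a strict maximum and $E>-5/18$. In this direction $E$ increases, so $Z^2\geq(d-1)(\sin^2Y-\sin^2\beta)$. Consequently $Y$ decreases through the interval $[\pi/4,3\pi/4]$, on which $Z\geq1/\sqrt2$. By \eqref{energy}, $E$ gains at least $\frac12\int Z\,dY\geq\pi/(4\sqrt2)>5/18$ there. It thus becomes positive, and (E) applies.
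\end{proof}

\section{Some preparatory comparison results}\label{sec.prep}

We first recall two standard facts of parabolic theory, see \cite{LSU,QS}.

\smallskip

\noindent (F1) The function $w=(v-j\pi)/r$ is a radial solution in $\mathbb{R}^{d+2}$ to
\begin{equation}\label{eqw}
w_t=\Delta_{\mathbb{R}^{d+2}}w+\frac{d-1}{2r^3}\big(2rw-\sin(2rw)\big).
\end{equation}
The nonlinearity is smooth, and locally Lipschitz in $w$ uniformly in $r$. Bounded solutions are smooth across $r=0$. A continuous datum with $(v_0-j\pi)/r$ bounded generates a solution on a maximal interval $[0,T)$, and $\sup_r|v-j\pi|/r$ is unbounded as $t\to T$ if $T<\infty$. When $v_0$ is bounded, this solution is bounded by Lemma \ref{lem.comp} below, so it is regular.

\smallskip

\noindent (F2) A solution with $|v|\leq L$ for $t\geq0$ satisfies $|v_t|\leq C(d,L)(r^{-2}+t^{-1})$. A uniformly bounded sequence of solutions, whose continuous initial data converge locally uniformly on $(0,\infty)$, has a subsequence which converges to a solution, locally uniformly for $r>0$ and $t\geq0$.

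\smallskip

In the next two lemmas $0<R\leq\infty$ and $Q=(0,R)\times(t_1,t_2]$. By the \emph{outer boundary} of $Q$ we mean its bottom together with, if $R<\infty$, the side $r=R$.

\begin{lemma}\label{lem.comp}
Let $\underline v$ and $\overline v$ be a subsolution and a supersolution to Eq. \eqref{eq1} in $Q$, of class $C^1$ and piecewise $C^2$, continuous up to the outer boundary and ordered on it. If $R=\infty$, assume that $\underline v-\overline v\leq Cr$ for large $r$. Assume also that, uniformly in $t$, either $\underline v\leq\overline v$ for small $r$, or
$$
\limsup_{r\to0}\underline v\leq j\pi\leq\liminf_{r\to0}\overline v \quad \text{for some } j\in\mathbb{Z}.
$$
Then $\underline v\leq\overline v$ in $Q$.
\end{lemma}

\begin{proof}
Let $w=\underline v-\overline v$. There is $r_0>0$ such that, wherever $w>0$ and $r<r_0$, both functions lie in $[j\pi-\pi/4,j\pi+\pi/4]$. On this interval $\sin2v$ is increasing. Hence $w_t\leq\Delta w+\lambda w$ on $\{w>0\}$, with $\lambda=(d-1)/r_0^2$, and $w$ is bounded from above near $r=0$. The maximum principle gives $w\leq\varepsilon e^{\lambda t}(r^{2-d}+r^2+2d(t-t_1))$ for every $\varepsilon>0$.
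\end{proof}

The next lemma requires no regularity at the origin.

\begin{lemma}\label{lem.univ}
If an admissible solution satisfies $v\leq j\pi$ on the outer boundary of $Q$, then $v\leq j\pi$ in $Q$. The same holds for the reverse inequality. In particular, an admissible solution with $|v(\cdot,t_1)|\leq L\in\pi\mathbb{N}$ satisfies $|v|\leq L$ at all later times.
\end{lemma}

\begin{proof}
For $\lambda>0$, the solution $j\pi+\psi(r/\lambda)$ lies above $v$ on the outer boundary. It also lies above $v$ for small $r$, because $v=o(r^{2-d})$. We apply Lemma \ref{lem.comp} and let $\lambda\to0$.
\end{proof}

\begin{lemma}\label{lem.prop}
There is $C_1=C_1(d,L)$ with the following property. If an admissible solution satisfies $|v|\leq L$, and $v(\cdot,t_1)\leq\alpha$ on $[R/2,2R]$, then $v(R,t)\leq\alpha+C_1(t-t_1)/R^2$ for $t\geq t_1$.
\end{lemma}

\begin{proof}
On $[R/2,2R]$ we have $v_t\leq\Delta v+2(d-1)/R^2$, and we compare $v$ with $\alpha+8L(r-R)^2/R^2+C_1(t-t_1)/R^2$.
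\end{proof}

Expanders now provide a criterion for regularity, and $\chi$ provides a criterion for blow-up.

\begin{lemma}\label{lem.reg}
Let $0<\alpha<\pi/2+\Lambda$. There are $K\geq1$ and $C$, depending only on $d$, $L$ and $\alpha$, with the following property. If $v$ is a regular solution on $[t_1,t_2)$ with pole value $0$, $|v|\leq L$ and $v(\cdot,t_1)\leq\alpha$ on $(0,2R]$, then
$$
v(r,t)\leq\frac{Cr}{\sqrt{t-t_1}} \quad \text{for } r\leq R, \quad t\in(t_1,t_2), \quad t-t_1\leq\frac{R^2}{K^2}.
$$
\end{lemma}

\begin{proof}
By \eqref{Lambda} there are $a>0$ and $\alpha'$ such that $\alpha<\alpha'<g_a(\infty)$. We fix $K\geq1$ with $g_a\geq\alpha'$ on $[K/2,\infty)$ and $C_1/K^2\leq\alpha'-\alpha$. Since $g_a>0$, we have $\min\{\alpha',c\xi\}\leq g_a(\xi)\leq C\xi$ for some $c,C>0$. Let
$$
\overline v=g_a\big(r/\sqrt{t-t_1+\delta}\big), \quad 0<\delta\leq R^2/K^2.
$$
As $v(r,t_1)/r$ is bounded, $v\leq\overline v$ at $t=t_1$ on $(0,R]$ when $\delta$ is small. On $r=R$, Lemma \ref{lem.prop} gives $v\leq\alpha'\leq\overline v$ for $t-t_1\leq R^2/K^2$. We conclude by Lemma \ref{lem.comp}.
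\end{proof}

\begin{lemma}\label{lem.blow}
There is $\xi_L\in(0,1)$, depending only on $d$ and $L$, with the following property. Let $v$ be an admissible solution on $[t_1,t_2]$ with $|v|\leq L$, and let $\sqrt{t_2-t_1}\leq R\leq\infty$. Assume that $v(r,t_1)\geq\beta$ for $\xi_L\sqrt{t_2-t_1}\leq r<R$ and, if $R<\infty$, that $v(R,\cdot)\geq\beta$ on $[t_1,t_2]$. Then $v(\cdot,t_2)\geq\beta$ on $(0,R)$.
\end{lemma}

\begin{proof}
We choose $\xi_L$ with $\chi(\xi_L)\leq-L$, and we extend $\chi$ from $(0,1]$ by the constant $\beta$. Since $\sin2\beta<0$, the function $\chi(r/\sqrt{t_2-t})$ is a $C^1$ subsolution. It lies below $v$ on the outer boundary and, on each interval $[t_1,t_2-\delta]$, for small $r$. We apply Lemma \ref{lem.comp} and let $t\to t_2$.
\end{proof}

\section{Proof of Theorems \ref{th.threshold} and \ref{th.cont}}\label{sec.unique}

\begin{proof}[Proof of Theorem \ref{th.threshold}]
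By Lemma \ref{lem.univ}, all admissible solutions with datum $v_0$ are bounded by a common constant $L$.

\step{Step 1. Existence of regular solutions.} Assume that
$$
\limsup_{r\to0}|v_0(r)-j\pi|<\alpha<\frac{\pi}{2}+\Lambda,
$$
and fix $R$ with $|v_0-j\pi|\leq\alpha$ on $(0,2R]$. Let $v^n$ be the regular solution with datum
\begin{equation}\label{approx}
v_0^n=j\pi+\min\{1,nr\}(v_0-j\pi).
\end{equation}
Lemma \ref{lem.reg}, applied to $\pm(v^n-j\pi)$, gives $|v^n-j\pi|\leq Cr/\sqrt t$ for $r\leq R$ and $t\leq R^2/K^2$, as long as $v^n$ exists. By (F1), $v^n$ exists on this whole time interval. By (F2), a subsequence converges to an admissible solution with datum $v_0$, which is regular for $t>0$ with pole value $j\pi$.

Taking $j=1$ we obtain the existence in part (a). Under the assumption of part (c) we can take both $j=0$ and $j=1$, which proves (c).

\step{Step 2. The minimal solution with constant datum.} Let $\ell\in(\pi/2+\Lambda,\pi)$. For $\varepsilon>0$, let $v_\varepsilon$ be the bounded solution to Eq. \eqref{eq1} in $(\varepsilon,\infty)\times(0,\infty)$ with
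$$
v_\varepsilon(\varepsilon,t)=0, \qquad v_\varepsilon(r,0)=\ell\min\{1,r/\varepsilon-1\}.
$$
The coefficients are bounded in this domain, so the usual comparison principle applies. It shows that $0\leq v_\varepsilon\leq\pi$ and that $v_\varepsilon$ increases as $\varepsilon$ decreases. The limit as $\varepsilon\to0$ is a solution with datum $\ell$. Since $v_\varepsilon(\lambda r,\lambda^2t)=v_{\varepsilon/\lambda}(r,t)$, this limit is self-similar:
$$
\lim_{\varepsilon\to0}v_\varepsilon(r,t)=g(r/\sqrt t), \qquad 0\leq g\leq\pi, \qquad g(\infty)=\ell.
$$
By Lemma \ref{lem.bounded}, $g=g_a$ or $g=\pi-g_a$ for some $a>0$. The first option contradicts $\ell>\pi/2+\Lambda$. Hence $g(0)=\pi$.

\step{Step 3. The minimal solution avoids the equator.} Assume that $g(\xi_0)=\pi/2$ for some $\xi_0>0$. Then $v_\varepsilon\leq\pi/2$ on the parabolic boundary of the region $\{\varepsilon<r<\xi_0\sqrt t\}$, and therefore in the whole region. Letting $\varepsilon\to0$ we get $g\leq\pi/2$ on $(0,\xi_0)$, which contradicts $g(0)=\pi$. Thus $\pi/2<g<\pi$ on $(0,\infty)$, and \eqref{div} gives $g'<0$. In particular,
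\begin{equation}\label{gbound}
0<\pi-g(\xi)\leq\min\{\pi-\ell,C\xi\}.
\end{equation}

\step{Step 4. All admissible solutions are trapped.} Let $v_0$ satisfy \eqref{cond.u}. We choose $\pi/2+\Lambda<\ell<\ell'<\pi$ and $R>0$ such that $\ell'<v_0<2\pi-\ell'$ on $(0,R]$, and we let $g$ be the profile from Step 2 with $g(\infty)=\ell$. Let $v$ be any admissible solution with datum $v_0$. By continuity, there is $t_0>0$ such that
$$
g(R/\sqrt t)\leq\ell'\leq v(R,t)\leq2\pi-\ell', \quad 0<t\leq t_0.
$$
Lemma \ref{lem.univ} gives $v\geq0$ in $(0,R]\times[0,t_0]$. Hence $v\geq v_\varepsilon$ on the parabolic boundary of $(\varepsilon,R)\times(0,t_0]$, and so in its interior. We let $\varepsilon\to0$ and repeat the argument for $2\pi-v$. Together with \eqref{gbound}, this yields
\begin{equation}\label{trap}
|v(r,t)-\pi|\leq\min\Big\{\pi-\ell,\frac{Cr}{\sqrt t}\Big\}, \quad (r,t)\in(0,R]\times(0,t_0].
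\end{equation}

\step{Step 5. Uniqueness for short times.} Let $v_1$, $v_2$ be admissible solutions with datum $v_0$, and take $t_0$ such that both satisfy \eqref{trap}. Since $\pi-\ell<\pi/2$, the functions
$$
\zeta_i=\operatorname{artanh}\big(\sin(v_i-\pi)\big), \quad i=1,2,
$$
are bounded in $(0,R]\times[0,t_0]$ by a constant $B=B(\ell)$, and $1\leq d\zeta_i/dv_i\leq\cosh B$. A direct calculation shows that they solve
$$
\zeta_t=\Delta\zeta-\tanh\zeta\,\Big(\zeta_r^2+\frac{d-1}{r^2}\Big).
$$
Set $w=\zeta_1-\zeta_2$ and $c=(\cosh B)^{-2}$, and fix $\gamma\in(0,1)$ with $\gamma+2B\gamma^2<c$. We claim that
\begin{equation}\label{mp}
w\leq\max_{[0,t_0]}|w(R,\cdot)|+\varepsilon r^{-\gamma} \quad \text{for every } \varepsilon>0.
\end{equation}
If not, $w-\varepsilon r^{-\gamma}$ attains a positive maximum at a point with $0<r<R$ and $0<t\leq t_0$. At this point $w_t\geq0$, $\Delta w\leq\varepsilon\Delta r^{-\gamma}\leq0$ and $|w_r|=\gamma\varepsilon r^{-\gamma-1}\leq\gamma w/r$. Writing $p=\partial_r\zeta_2$ and using $0<w\leq2B$, we find
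\begin{align*}
0\leq w_t-\Delta w&=-(\tanh\zeta_1-\tanh\zeta_2)\Big(p^2+\frac{d-1}{r^2}\Big)-\tanh\zeta_1\,(2pw_r+w_r^2)\\
&\leq(-c+\gamma+2B\gamma^2)\,w\,\big(p^2+r^{-2}\big)<0,
\end{align*}
a contradiction. Letting $\varepsilon\to0$ in \eqref{mp} and exchanging the two solutions, we obtain
\begin{equation}\label{inner}
D:=\sup_{(0,R]\times[0,t_0]}|v_1-v_2|\leq\cosh B\,\max_{[0,t_0]}|v_1-v_2|(R,\cdot).
\end{equation}
For $r\geq R/2$, the difference $v_1-v_2$ is a bounded solution to a linear equation whose potential is at most $4(d-1)/R^2$ in absolute value. It vanishes at $t=0$. By comparison, for every $\lambda>0$,
\begin{equation}\label{outer}
|v_1-v_2|\leq D\exp\Big[\Big(\lambda^2+\frac{4(d-1)}{R^2}\Big)t-\lambda\Big(r-\frac R2\Big)\Big], \quad r\geq\frac R2, \ t\leq t_0.
\end{equation}
We choose $\lambda$ with $e^{-\lambda R/2}\cosh B\leq1/4$, and then reduce $t_0$ so that $\exp[(\lambda^2+4(d-1)/R^2)t_0]\leq2$. Then \eqref{inner} and \eqref{outer} give $D\leq D/2$. Hence $D=0$, and $v_1=v_2$ on $(0,\infty)\times[0,t_0]$.

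\step{Step 6. End of the proof.} Let $v$ be the solution from Step 1 with $j=1$, extended by (F1) to its maximal interval of regularity $(0,T^*)$. For every $t\in[0,T^*)$ the function $v(\cdot,t)$ satisfies \eqref{cond.u}. By Step 5, any admissible solution which agrees with $v$ up to time $t$ agrees with it a little longer. Since both are continuous, part (a) follows.

Let now $\ell$ be as in part (b). The solution $g(r/\sqrt t)$ from Step 2 is regular for all $t>0$, so by (a) it is the only admissible solution with datum $\ell$. In particular, $g$ is the only expander with limit $\ell$. The rescaled solutions $v(\lambda r,\lambda^2t)$ are bounded by $L$, and their data converge to $\ell$ locally uniformly as $\lambda\to0$. By (F2) and this uniqueness, they converge to $g(r/\sqrt t)$. Taking $t=1$ gives the convergence in (b) on compact subsets of $(0,\infty)$, and \eqref{trap} extends it up to $\xi=0$.
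\end{proof}

It only remains to identify the trace at the blow-up time.

\begin{proof}[Proof of Theorem \ref{th.cont}]
The assertions on $b$ and $g$ follow from Proposition \ref{prop.sep} and Theorem \ref{th.threshold}(b). The solution $v$ is bounded by Lemma \ref{lem.univ}. By (F2) it extends continuously to $t=T$ for $r>0$, and $|v_t|\leq C/r^2$ for $r\leq1$ and $t\geq T/2$. For fixed $\xi>0$ and small $r$ we thus have
$$
\big|v(r,T)-v(r,T-r^2/\xi^2)\big|\leq C\xi^{-2}.
$$
By \eqref{before}, $v(r,T-r^2/\xi^2)\to f(\xi)$ as $r\to0$. Letting first $r\to0$ and then $\xi\to\infty$, we deduce that $v(r,T)\to b$. Before time $T$ there is no other admissible solution, by Theorem \ref{th.threshold}(a) applied to $v+\pi$. After time $T$, we apply parts (a) and (b) of the same theorem to the datum $v(\cdot,T)$.
\end{proof}

\section{Proof of Theorem \ref{th.global}}\label{sec.global}

We begin with a form of Sturm's principle.

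\begin{lemma}\label{lem.sturm}
If a regular solution on $[t_1,t_2]$ satisfies \eqref{H} at time $t_1$, then it satisfies \eqref{H} at all later times. Moreover, for $t>t_1$ and $\vartheta\in\pi/2+\pi\mathbb{Z}$,
\begin{equation}\label{Hstrong}
v(r_2,t)\leq\vartheta \quad \text{implies} \quad v(r,t)\leq\vartheta \ \text{ for all } r<r_2.
\end{equation}
\end{lemma}

\begin{proof}
The bounded function $w=v-\vartheta$ solves a linear equation whose coefficients are bounded away from $r=0$, and it has a fixed sign near $r=0$. If this sign is positive, then $w(\cdot,t_1)\geq0$ by \eqref{H}, and $w\geq0$ by Lemma \ref{lem.comp}.

Assume that the sign is negative and that $w(r_1,t)>0>w(r_2,t)$ for some $r_1<r_2$. By the maximum principle, the component of $\{w>0\}$ in $(0,\infty)\times[t_1,t]$ containing $(r_1,t)$ reaches time $t_1$. It therefore contains a curve joining $(r_1,t)$ to a point $(r_1',t_1)$. The component of $\{w<0\}$ containing $(r_2,t)$ lies to the right of this curve. For the same reason, it contains a point $(r_2',t_1)$, and $r_2'>r_1'$. This contradicts \eqref{H} at time $t_1$.

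Finally, let $w(r_1,t)>0$ with $t>t_1$. Then $w(r_1,\cdot)>0$ on some interval $[t',t]$, and \eqref{H} gives $w\geq0$ on $[r_1,\infty)\times[t',t]$. The strong maximum principle gives $w(r,t)>0$ for $r>r_1$, which is \eqref{Hstrong}.
\end{proof}

The main part of the proof is the following description of a singularity.

\begin{proposition}\label{prop.blow}
Let $v_0$ be as in Theorem \ref{th.global} and assume that the regular solution with datum $v_0$ has a finite maximal time $T$. Then \eqref{before} holds for some fundamental shrinker.
\end{proposition}

\begin{proof}
Let $|v|\leq L$. By \eqref{H}, $v\geq-\pi/2$. Lemma \ref{lem.reg}, applied to $-v$ with arbitrarily large $R$, gives
\begin{equation}\label{lower}
v(r,t)\geq-Cr/\sqrt t.
\end{equation}
We pass to the self-similar variables $V(\xi,\tau)=v(\xi\sqrt{T-t},t)$, $\tau=-\ln(T-t)$, in which
\begin{equation}\label{eqV}
V_\tau=\frac{1}{\rho_-}(\rho_-V_\xi)_\xi-\frac{d-1}{2\xi^2}\sin2V.
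\end{equation}
Let $K$ be the constant of Lemma \ref{lem.reg} for $\alpha=\pi/2+\Lambda/2$. Then
\begin{equation}\label{must}
\sup_{0<\xi\leq2K}V(\xi,\tau)>\frac{\pi}{2}+\frac{\Lambda}{2} \quad \text{for every } \tau.
\end{equation}
Indeed, if \eqref{must} failed at the time $t_1$, Lemma \ref{lem.reg} with $R=K\sqrt{T-t_1}$ and \eqref{lower} would keep $|v|/r$ bounded as $t\to T$, contradicting (F1).

\step{Step 1. The limit set.} Struwe's monotonicity formula \cite{St88} takes here the form
$$
\frac{d}{d\tau}\,\frac12\int_0^\infty\Big(V_\xi^2+\frac{d-1}{\xi^2}\sin^2V\Big)\rho_-\,d\xi=-\int_0^\infty V_\tau^2\rho_-\,d\xi,
$$
so the right hand side is integrable as $\tau\to\infty$. Let $\Omega$ be the set of limit points of $V(\cdot,\tau)$ as $\tau\to\infty$, for the locally uniform convergence on $(0,\infty)$. Since $V$ is bounded, interior estimates show that $\Omega$ is non-empty, compact and connected. Moreover, if $V(\cdot,\tau_n)\to F$, then $V(\cdot,\tau_n+s)\to F$ uniformly for $s\in[0,1]$, and $F$ is a bounded solution to \eqref{ODE.b}.

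Every $F\in\Omega$ satisfies \eqref{H}, and $F\geq0$ by \eqref{lower}. In view of Lemma \ref{lem.bounded}, a profile $j\pi-f_a$ crosses an equatorial level downwards, and so does a profile $j\pi+f_a$ with more than one crossing. Hence $F$ is $0$, or $\pi/2$, or a fundamental shrinker, or else $F\geq\pi$.

\step{Step 2. Exclusion of the cases $F=0$ and $F\geq\pi$.} If $0\in\Omega$, then $V(2K,\tau)<\pi/2$ for some large $\tau$. By \eqref{Hstrong}, $V(\cdot,\tau)\leq\pi/2$ on $(0,2K]$, contradicting \eqref{must}.

Assume that $V(\cdot,\tau_n)\to F\geq\pi$, and let $t_n$ correspond to $\tau_n$. For large $n$, the assumptions of Lemma \ref{lem.blow} hold on the interval $[t_n,(t_n+T)/2]$ with $R=\sqrt{T-t_n}$. Thus $v\geq\beta$ near $r=0$ at the time $(t_n+T)/2<T$. This is impossible, as the pole value is $0$.

\step{Step 3. Exclusion of the equator.} By \eqref{tail}, the map $F\mapsto F(\infty)$ is continuous on $\Omega$. By Proposition \ref{prop.sep}, its values at fundamental shrinkers exceed $\Theta_*>\pi/2$. Since $\Omega$ is connected, $\pi/2\in\Omega$ implies $\Omega=\{\pi/2\}$. Assume that this is the case, so that $w:=V-\pi/2\to0$ locally uniformly on $(0,\infty)$.

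By \eqref{hardy}, we can fix $\kappa$ with $(d-2)^2/4<\kappa<d-1$. As $(d-2)^2/4$ is the best constant in Hardy's inequality, there are $\delta\in(0,1)$, $\lambda>0$ and a function $\varphi>0$ on $(\delta,1)$ such that
$$
\frac{1}{\rho_-}(\rho_-\varphi')'+\frac{\kappa}{\xi^2}\varphi=\lambda\varphi, \qquad \varphi(\delta)=\varphi(1)=0.
$$
For large $\tau$ we have $w\leq\Lambda/2$ on $[\delta,2K]$. If $w(\cdot,\tau)\leq0$ at some point of $[\delta,1]$, then \eqref{Hstrong} gives $w(\cdot,\tau)\leq0$ on $(0,\delta]$, and \eqref{must} fails. Hence $w>0$ on $[\delta,1]$ for all large $\tau$. Since $w$ is small there, \eqref{eqV} gives
$$
w_\tau\geq\frac{1}{\rho_-}(\rho_-w_\xi)_\xi+\frac{\kappa}{\xi^2}w, \quad \delta\leq\xi\leq1.
$$
The positive function $J(\tau)=\int_\delta^1w\varphi\rho_-\,d\xi$ then satisfies $J'\geq\lambda J$, which contradicts $w\to0$. We have proved that $\Omega$ consists of fundamental shrinkers.

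\step{Step 4. The blow-up rate.} The elements of the compact set $\Omega$ are increasing and vanish at the origin. There is therefore $\delta\in(0,1)$ such that $\max_{F\in\Omega}F(2\delta)<\pi/2$. By \eqref{Hstrong}, $V\leq\pi/2$ on $(0,2\delta]$ for large $\tau$. For $t_1$ close to $T$, we apply Lemma \ref{lem.reg} with $R=\delta\sqrt{T-t_1}$ at the time $t=t_1+R^2/K^2$. Together with \eqref{lower} and $|v|\leq L$, this gives $|v|\leq Cr/\sqrt{T-t}$ for $t$ close to $T$.

Thus $V/\xi$ is bounded, and interior estimates for \eqref{eqw} show that it is precompact for the locally uniform convergence on $[0,\infty)$. Consequently, the set $\mathcal{I}=\{a:f_a\in\Omega\}$ is the set of limit points of $V_\xi(0,\tau)$, and it is an interval.

\step{Step 5. Convergence to a single profile.} Assume that $\mathcal{I}$ is not a point. By Lemma \ref{lem.bounded}, the map $a\mapsto f_a(\infty)$ is injective on $\mathcal{I}$, so there is an interior point $a$ of $\mathcal{I}$ with $f_a(\infty)\neq v(1,T)$. The function
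$$
z(r,t)=\frac1r\Big[v(r,t)-f_a\Big(\frac{r}{\sqrt{T-t}}\Big)\Big]
$$
is a difference of two solutions to \eqref{eqw}. It is thus a radial solution to $z_t=\Delta z+qz$ in the unit ball of $\mathbb{R}^{d+2}$, with $q$ bounded on compact time intervals, and $z(1,t)\neq0$ for $t$ close to $T$. For such solutions the number of zeros in $[0,1]$ is finite and non-increasing, and it drops whenever $z(0,t)=0$, see \cite{CP96} or \cite[Theorem 52.28]{QS}. Hence $z(0,t)\neq0$ for $t$ close to $T$. However, $\sqrt{T-t}\,z(0,t)=V_\xi(0,\tau)-a$ changes sign infinitely many times, because $a$ is interior to $\mathcal{I}$. This contradiction shows that $\Omega$ is a single fundamental shrinker.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.global}]
By Theorem \ref{th.threshold}(a), the regular solution with datum $v_0$ is the only admissible one on its interval of existence. Assume that this interval ends at $T_1<\infty$. By Proposition \ref{prop.blow} and Theorem \ref{th.cont}, the solution has a unique admissible continuation, which satisfies \eqref{after} and is regular with pole value $\pi$ on a maximal interval $(T_1,T_2)$.

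The trace $v(\cdot,T_1)$ satisfies \eqref{H}, since this condition passes to pointwise limits. As the trace takes values in $(\pi/2,\pi)$ near the origin, its approximations \eqref{approx} with $j=1$ also satisfy \eqref{H} for large $n$. By Lemma \ref{lem.sturm}, the continuation satisfies \eqref{H} on $(T_1,T_2)$. We can therefore repeat the argument for $v-\pi$, starting from any time in this interval. The pole value increases by $\pi$ at each singular time and $v$ remains bounded by Lemma \ref{lem.univ}, so the process ends after a finite number $k$ of steps. This proves the uniqueness and the first two properties.

Assume finally that $v_0(r)\to n\pi$ as $r\to\infty$. Lemma \ref{lem.prop}, applied to $\pm v$, shows that $v(r,t)\to n\pi$ as $r\to\infty$ for every $t$. Fix $t_1$ after the last singular time, so that $v$ is regular on $[t_1,\infty)$ with pole value $k\pi$. By \eqref{H} we have $v\geq k\pi-\pi/2$, whence $n\geq k$.

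If $n>k$, then $v(r,t_1)-k\pi\geq\beta$ for large $r$. Lemma \ref{lem.blow}, with $R=\infty$ and large $t_2$, gives $v(\cdot,t_2)\geq k\pi+\beta$, which contradicts the pole value. Hence $n=k$. Condition \eqref{H} then gives $|v-k\pi|\leq\pi/2$ for $t\geq t_1$, and Lemma \ref{lem.reg} with arbitrarily large $R$ yields
$$
|v(r,t)-k\pi|\leq\frac{Cr}{\sqrt{t-t_1}}, \quad r>0, \quad t>t_1.
$$
This proves the convergence as $t\to\infty$.
\end{proof}

\end{document}
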